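\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, margin = 2.54cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bB}{\mathbf{B}}

\begin{document}
\title{The $N^{7/5}$ Law and the Threshold of Stability\\ in the Renormalized Nelson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground-state energy of $N$ particles in the massless renormalized Nelson model, with arbitrary coupling constant $\alpha$, when the particles repel each other through a Coulomb potential of strength $U$. We prove that the energy is bounded below by a constant times $N$ if and only if $U > U_c = 4\pi^2\alpha$. At the threshold it equals $-2AU_c^2N^{7/5} + O(N^{7/5 - 1/100})$, where $A$ is the constant in Dyson's formula for the charged Bose gas. We prove the same formula for $N$ bosonic Fr\"ohlich polarons at critical repulsion, for every coupling, and for the Pekar--Tomasevich functional. The last case was conjectured by Benguria, Frank, and Lieb, whose upper bound we use. The matching lower bound comes from completing a square and requires no information on Bose--Einstein condensation.
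\end{abstract}

\section{Introduction}
In the Nelson model \cite{N}, non-relativistic particles are coupled linearly to a quantized scalar field. With a massless field and a Coulomb repulsion between the particles it is also the model of electrons in a piezoelectric crystal \cite{B2}. The Hamiltonian is
\begin{equation}
H_\Lambda \equiv \tfrac12 T + H_f + \sum_{j = 1}^N\Phi\big(v\chi_\Lambda e^{-ikx_j}\big) + UV, \qquad T \equiv -\sum_{j = 1}^N\Delta_j, \qquad V \equiv \sum_{i < j}\frac{1}{|x_i - x_j|},
\label{hamiltonian}
\end{equation}
on $L^2(\R^{3N})\otimes\mathcal{F}$, with $\mathcal{F}$ the bosonic Fock space over $L^2(\R^3)$. Here $H_f = \int\omega(k)a_k^\dagger a_k\,dk$ with $\omega(k) = |k|$, and $\Phi(f) = a(f) + a^\dagger(f)$ with $a(f) = \int\overline{f(k)}a_k\,dk$. The form factor is $v(k) = \sqrt{\alpha}\,|k|^{-1/2}$, where $\alpha > 0$, and $U \geq 0$ is the strength of the repulsion. To define the ultraviolet cutoff we fix a smooth radial probability density $\mu$, supported in the unit ball, with $\widehat{\mu}(k) = \int e^{-ikx}\mu(x)\,dx \geq 0$. Then $\chi_\Lambda$ is the Fourier transform of $\mu_\Lambda(x) \equiv \Lambda^3\mu(\Lambda x)$.

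The cutoff can be removed after adding the constant
\begin{equation}
Q_\Lambda \equiv N\int\frac{v(k)^2\chi_\Lambda(k)^2}{k^2/2 + |k|}\,dk.
\end{equation}
We use this theorem of Nelson in the form proved by Matte and M\o ller \cite[Theorem 2.4 and Section 5]{MM}: as $\Lambda \to \infty$ through the integers, the semigroup of $H_\Lambda + Q_\Lambda$ converges in norm to that of a self-adjoint, bounded-below operator $\widehat{H}$, which does not depend on the shape of the cutoff. In particular,
\begin{equation}
E_N(U) \equiv \inf\operatorname{spec}\widehat{H} = \lim_{\Lambda \to \infty}\inf\operatorname{spec}(H_\Lambda + Q_\Lambda).
\label{limit}
\end{equation}

Our subject is the growth of $E_N(U)$ with $N$. Bley \cite{B1} gave explicit lower bounds on $E_N(0)$ of order $-N^3\log^2N$. Matte and M\o ller \cite{MM} removed the logarithm and showed that $-N^3$ is the true order. Without repulsion the system therefore collapses, and one would like to know how much repulsion prevents this. Two static particles attract each other through the field with the potential $-U_c/|x|$, where
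\begin{equation}
U_c \equiv 4\pi^2\alpha,
\end{equation}
so $U_c$ is the natural candidate for the threshold. But the attraction is retarded, the repulsion is not, and the self-energy of a static particle is infinite. It is known that two particles do not bind if $U$ is large enough \cite{B2}. We are not aware of a lower bound linear in $N$ for any value of $U$.

More is known about Fr\"ohlich's polaron model, which needs no counterterm. Its Hamiltonian is \eqref{hamiltonian} without cutoff, with $\omega = 1$ and $v(k) = \sqrt{\alpha}/(2^{3/4}\pi|k|)$, and the critical repulsion is $U_c = \sqrt{2}\alpha$. Griesemer and M\o ller \cite{GM} proved instability for $U < U_c$. Frank, Lieb, Seiringer, and Thomas \cite{FLST} proved a linear lower bound for $U > U_c$ and asked what happens at $U = U_c$. For bosons this question was taken up by Benguria, Frank, and Lieb \cite{BFL} in the Pekar--Tomasevich approximation, where the field is classical. The critical functional is
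\begin{equation}
\mathcal{P}_U(\psi) \equiv \big(\psi, (\tfrac12T + UV)\psi\big) - UD(\rho_\psi), \qquad D(\rho) \equiv \frac12\iint\frac{\rho(x)\rho(y)}{|x - y|}\,dx\,dy,
\end{equation}
where $\rho_\psi$ is the one-particle density of the normalized function $\psi \in H^1(\R^{3N})$. Let $E_N^{\rm PT}(U)$ be its infimum, and let
\begin{gather}
-A \equiv \inf\left\{\int_{\R^3}|\nabla\phi|^2 - I_0\int_{\R^3}|\phi|^{5/2} : \|\phi\|_2 = 1\right\},\label{dyson}\\
I_0 \equiv 2^{1/2}\pi^{-3/4}\int_0^\infty\big(1 + r^4 - r^2\sqrt{r^4 + 2}\big)\,dr = \frac25\left(\frac{2}{\pi}\right)^{1/4}\frac{\Gamma(3/4)}{\Gamma(5/4)}.\label{foldy}
\end{gather}
Up to the choice of units these are the constants found by Dyson \cite{D} and Foldy \cite{F} for the charged Bose gas. In our units, \cite[Theorem 1.1]{BFL} and the error estimate stated after it say that, for large $N$,
\begin{equation}
-2^{2/5}\cdot2AU^2N^{7/5}(1 + o(1)) \leq E_N^{\rm PT}(U) \leq -2AU^2N^{7/5}(1 - CN^{-1/35}),
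\label{bfl}
\end{equation}
the upper bound being obtained with symmetric $\psi$. Those authors conjectured that the upper bound is the correct one. Their lower bound uses two copies of the state to reduce the problem to the two-component Bose gas. This costs the factor $2^{2/5}$, and it gives no bound for a quantized field, where to our knowledge even the power of $N$ was unknown.

Our main results are the following. Both hold for every $\alpha > 0$.

\begin{theorem}[Nelson model]
\label{theorem.nelson}
Let $U_c = 4\pi^2\alpha$.
\begin{itemize}
\item[(a)] There is a constant $C = C(\alpha)$ such that, for all $N$,
\begin{equation}
\big|E_N(U_c) + 2AU_c^2N^{7/5}\big| \leq CN^{7/5 - 1/100}.
\label{main}
\end{equation}
\item[(b)] If $U > U_c$, then $E_N(U) \geq -C(\alpha, U)N$ for all $N$, and $\lim_{N \to \infty}E_N(U)/N$ exists.
\end{itemize}
Since $E_N(U)$ is non-decreasing in $U$, a linear lower bound holds if and only if $U > U_c$.
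\end{theorem}

\begin{theorem}[Polaron model]
\label{theorem.polaron}
Let $U_c = \sqrt{2}\alpha$. Then \eqref{main} holds for the ground-state energy of $N$ Fr\"ohlich polarons with repulsion $U_c$, and it holds for $E_N^{\rm PT}(U_c)$.
\end{theorem}

We impose no symmetry on the wave functions, so the lower bounds hold for any statistics. The trial states for \eqref{main} are symmetric, so that formula also holds for bosons. The upper bounds are those of \cite{BFL}, carried through the renormalization in the case of the Nelson model. What is new here is the lower bounds. We have not optimized the exponent $1/100$.

Let us explain the method. For the charged Bose gas the power $7/5$ was established by Dyson \cite{D} and by Conlon, Lieb, and Yau \cite{CLY}, and the sharp constants by Lieb and Solovej \cite{LS1, LS2, So}. The sharp lower bounds there proceed by proving condensation in small boxes and then justifying Bogoliubov's approximation. We take a different route. At $U = U_c$, all the terms in the Hamiltonian other than $T$ add up, apart from a self-energy, to the square of an operator-valued electric field $\mathcal{E}$. For the kinetic energy we use the inequality
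\begin{equation}
T \geq \sum_j\big(\nabla_j\cdot F_j - |F_j|^2\big),
\label{hardy}
\end{equation}
familiar from the proof of Hardy's inequality. We take $F_j$ to be essentially the value at $x_j$ of a single vector field $F$, which is linear in $\mathcal{E}$ and in the empirical density $\sum_i\delta_{x_i}$. The only term that is not quadratic in these two quantities is $\sum_j|F(x_j)|^2$. To handle it we localize in configuration space, so that the numbers of particles in small cells are almost fixed. The essential point is that this has negligible cost even for cells smaller than the correlation length $N^{-2/5}$. After the localization the sum is bounded by an integral of $|F|^2$ against a fixed density, for every configuration. With the right choice of $F$ the quadratic terms then form a perfect square, and the self-interactions that are left over are Foldy's energy.

Several ingredients have earlier sources. The choice of $F$ is modeled on the logarithmic gradient of the collective-variable wave function of Bogoliubov and Zubarev \cite{BZ}. Putting field operators into \eqref{hardy} is a version of the commutator method of Lieb and Yamazaki \cite{LY}. The averaging over translations is in the spirit of \cite{CLY}. From \cite{FLST} we take the view of the field as an operator-valued background charge and, for part (b), the idea of a cutoff proportional to the local number of particles.

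In Section \ref{section.smeared} we prove the sharp lower bound for a general dispersion relation and a cutoff that grows like a power of $N$. In Section \ref{section.nelson} we remove the cutoff and prove Theorem \ref{theorem.nelson}. Section \ref{section.polaron} contains the proof of Theorem \ref{theorem.polaron}. Two auxiliary inequalities are proved in the appendices. Throughout, $X = (x_1, \ldots, x_N)$, $\mathcal{D}$ is the form domain of $T + H_f$, and $\langle\,\cdot\,\rangle$ is the expectation in the state under consideration. Constants $C$ may change from line to line and never depend on $N$ or on the cutoffs.

\section{Proof of the Lower Bound for Smeared Charges}
\label{section.smeared}
In this section $\omega$ is any measurable function with $0 < \omega(k) \leq \omega_0(1 + |k|)$ almost everywhere, and $H_f$ is the corresponding field energy. Constants depend only on $\omega_0$ and on fixed auxiliary functions such as $\mu$.

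\begin{theorem}
\label{theorem.smeared}
If $N \geq C$ and $2 \leq K \leq N^8$, then
\begin{equation}
\mathcal{H} \equiv T + H_f + \sum_{j = 1}^N\Phi\left(\frac{\omega^{1/2}\chi_K}{2\pi|k|}e^{-ikx_j}\right) + V \geq -AN^{7/5} - CN^{7/5 - 1/100}.
\end{equation}
\end{theorem}

We first rewrite $\mathcal{H}$ in terms of an electric field. Define the vector fields
\begin{gather}
e_x \equiv \sqrt{2\pi}\,\nabla(-\Delta)^{-1}\mu_K(\cdot - x), \qquad \mathcal{A}(y) \equiv \frac{i}{(2\pi)^{3/2}}\int\frac{k}{|k|}\,\omega(k)^{1/2}e^{iky}a_k\,dk,\nonumber\\
\mathcal{E} \equiv \mathcal{A} + \sum_je_{x_j}.
\end{gather}
For $\Psi \in \mathcal{D}$ the function $y \mapsto \mathcal{E}(y)\Psi$ is square integrable. Its unitary Fourier transform is
\[
\frac{ik}{|k|}\Big(\omega^{1/2}a_k + \frac{\chi_K}{2\pi|k|}\sum_je^{-ikx_j}\Big)\Psi.
\]
By Newton's theorem, $2(e_x, e_{x'}) = (\mu_K*\mu_K*|\cdot|^{-1})(x - x') \leq |x - x'|^{-1}$ and $|e_x(y)| \leq C|x - y|^{-2}$. Expanding the square, we find for normalized $\Psi$ that
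\begin{equation}
\langle\mathcal{H}\rangle \geq \langle T\rangle + \|\mathcal{E}\Psi\|^2 - N\|e_0\|^2,
\label{electric}
\end{equation}
where the norm of $\mathcal{E}\Psi$ includes the integration over $y$.

\subsection{Localization of the Occupation Numbers}
Fix a non-negative $\eta \in C_0^\infty((-1, 1)^3)$ with $\sum_{c \in \Z^3}\eta(x - c) = 1$, so that $\int\eta = 1$. For $s > 0$ and $c \in \Z^3$ put
\[
\eta_c(x) \equiv \eta(x/s - c), \qquad \Gamma_c \equiv s\big(c + [-1, 1]^3\big), \qquad n_c(X) \equiv \sum_j\eta_c(x_j).
\]
We call $\Psi$ \emph{$(s, m)$-rigid} if $|n_c(X) - n_c(X')| \leq m$ for all $c$ and all $X, X' \in \supp\Psi$. Multiplication by a function of $X$ preserves this property.

\begin{lemma}
\label{lemma.rigid}
For all $s, m > 0$ there is a locally finite family of smooth functions $\Theta_\xi$ on $\R^{3N}$ such that $\sum_\xi\Theta_\xi^2 = 1$, $\sum_\xi|\nabla\Theta_\xi|^2 \leq CN(sm)^{-2}$, and $\Theta_\xi\Psi$ is $(s, m)$-rigid for every $\xi$ and $\Psi$.
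\end{lemma}
\begin{proof}
Fix a non-negative $\zeta \in C_0^\infty(-1, 1)$ with $\sum_{l \in \Z}\zeta(u - l)^2 = 1$. For finitely supported $\xi : \Z^3 \to \Z$ let
\[
\Theta_\xi(X) \equiv \prod_c\zeta\big(2n_c(X)/m - \xi_c\big).
\]
On a bounded set of configurations only finitely many $n_c$ are non-zero, and $\zeta(0) = 1$. So the family is smooth and locally finite, and $\sum\Theta_\xi^2 = 1$. On the support of $\Theta_\xi$ we have $|n_c - m\xi_c/2| \leq m/2$. Since $\sum_l(\zeta\zeta')(u - l) = 0$, the cross terms between different $c$ drop out of $\sum_\xi|\nabla\Theta_\xi|^2$. What is left is at most $Cm^{-2}\sum_c|\nabla n_c|^2 = Cm^{-2}\sum_j\sum_c|\nabla\eta_c(x_j)|^2 \leq CN(sm)^{-2}$.
\end{proof}

\subsection{Completion of the Square}
Until the proof of Theorem \ref{theorem.smeared} we fix numbers
\begin{equation}
0 < s \leq R \leq 1, \qquad 0 < \eps \leq 1, \qquad m \geq \max(1, s^3R^{-4}),
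\label{parameters}
\end{equation}
and a normalized $(s, m)$-rigid state $\Psi \in \mathcal{D}$. Let $\rho$ be its one-particle density, so $\int\rho = N$. Then $\sqrt{\rho} \in H^1(\R^3)$ \cite{HO}, and we set
\[
t \equiv \int|\nabla\sqrt{\rho}|^2, \qquad \beta \equiv \nabla\rho/\rho,
\]
with $\beta = 0$ where $\rho = 0$. We have $\int\rho|\beta|^2 = 4t$ and $\sum_j\re(\nabla_j\Psi, \beta(x_j)\Psi) = \frac12\int\beta\cdot\nabla\rho = 2t$. Hence
\begin{equation}
\sum_j\big\|\big(\nabla_j - \tfrac12\beta(x_j)\big)\Psi\big\|^2 = \langle T\rangle - t.
\label{excess}
\end{equation}
The quantity $t$ will become the gradient term in \eqref{dyson}. Only the excess \eqref{excess} will be spent on correlations.

For $z \in \R^3$ define the local density
\begin{equation}
\lambda_z \equiv s^{-3}\Big(m + \max\Big\{\int\eta_c\rho \, : \, \operatorname{dist}(z, \Gamma_c) \leq R\Big\}\Big) \geq R^{-4}.
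\end{equation}
Since $\int\eta_c\rho = \langle n_c\rangle$, rigidity gives $n_c(X) \leq s^3\lambda_z$ for all these $c$ and all $X \in \supp\Psi$. From now on, functions of $k$ act on functions on $\R^3$ as Fourier multipliers. Let
\begin{equation}
L_z(k) \equiv (1 + \eps)\lambda_z\big[1 + \eps + C_0\eps^{-2}|sk|^3\log^2(2 + |sk|)\big],
\end{equation}
with $C_0$ from Lemma \ref{lemma.sampling}. By that lemma, for $X \in \supp\Psi$ and $F$ with values in a Hilbert space,
\begin{equation}
(1 + \eps)\sum_{j : |x_j - z| \leq R}|F(x_j)|^2 \leq (1 + \eps)\lambda_zs^3\sum_c\sup_{\Gamma_c}|F|^2 \leq (F, L_zF).
\label{sampling}
\end{equation}

Next we define two real radial multipliers $M_z$ and $B_z$ by
\begin{equation}
\tau_z \equiv \frac{8\pi\chi_K^2L_z}{|k|^4}, \qquad \varphi_z \equiv \tfrac12\arctan\sqrt{\tau_z}, \qquad M_z \equiv L_z^{-1/2}\sin\varphi_z, \qquad B_z \equiv \cos\varphi_z.
\end{equation}
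They satisfy
\begin{equation}
L_zM_z^2 + B_z^2 = 1, \qquad 0 \leq M_z \leq \min\big(R^2, \sqrt{2\pi}\,\chi_K|k|^{-2}\big).
\label{multipliers}
\end{equation}
In particular, $M_z$ decays rapidly, uniformly in $z$, and
\begin{equation}
\|M_z\delta_x\|_2^2 \leq CR, \qquad \|M_z\delta_x\|_{H^{1/2}}^2 \leq C\log K.
\label{kernel}
\end{equation}

Fix a real $\theta \in C_0^\infty$ supported in the unit ball with $\int\theta^2 = 1$, and let $\theta_z(x) \equiv R^{-3/2}\theta((x - z)/R)$. Then $\int\theta_z(x)^2\,dz = 1$. We patch the multipliers together into operators $\bM, \bB : L^2(\R^3) \to L^2(\R^3_z; L^2(\R^3))$,
\[
(\bM f)_z \equiv M_z(\theta_zf), \qquad (\bB f)_z \equiv B_z(\theta_zf).
\]
They act componentwise on vector-valued functions, and $\bM$ may also be applied to $\delta_x$ and its derivatives. The adjoints are $\bM^*g = \int\theta_zM_zg_z\,dz$ and $\bB^*g = \int\theta_zB_zg_z\,dz$. By the Cauchy--Schwarz inequality in $z$,
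\[
|(\bM^*g)(x)|^2 \leq \int_{|z - x| \leq R}|(M_zg_z)(x)|^2\,dz, \qquad \|\bB^*g\|^2 \leq \int\|B_zg_z\|^2\,dz.
\]
Combining this with \eqref{sampling} and \eqref{multipliers}, we obtain the inequality on which the proof rests: for every $X \in \supp\Psi$ and every square-integrable $g$ with values in a Hilbert space,
\begin{equation}
(1 + \eps)\sum_j|(\bM^*g)(x_j)|^2 + \|\bB^*g\|^2 \leq \|g\|^2.
\label{contraction}
\end{equation}

To a particle at $x$ we now associate the real vector-valued distribution $J_x \equiv \nabla\delta_x - \beta(x)\delta_x$. Its pairing with a vector field $F$ is $(J_x, F) = -\nabla\cdot F(x) - \beta(x)\cdot F(x)$. We also define the real quantities
\begin{gather}
G_x \equiv \bM J_x - 2\bB e_x, \qquad S(x) \equiv (\bM J_x, G_x) + \|e_x\|^2,\nonumber\\
W(x) \equiv (\bM^*G_x)(x), \qquad f_x \equiv \bB^*\bM\delta_x.
\end{gather}

\begin{lemma}
\label{lemma.square}
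\begin{equation}
\langle\mathcal{H}\rangle \geq t - \int\rho(x)\Big[S(x) + 2\eps^{-1}|W(x)|^2 + C\|f_x\|_{H^{1/2}}^2\Big]\,dx.
\end{equation}
\end{lemma}
\begin{proof}
Let $J \equiv \sum_jJ_{x_j}$ and $G \equiv \bM J - 2\bB\mathcal{E} = \sum_jG_{x_j} - 2\bB\mathcal{A}$. Since $\beta(x_j)\Psi$ and $\mathcal{E}\Psi$ are square integrable, so is $G\Psi$. The vector field for particle $j$ is
\begin{equation}
F_j \equiv -\big[\bM^*(G - G_{x_j})\big](x_j) = -\sum_{i \neq j}(\bM^*G_{x_i})(x_j) + 2\int f_{x_j}(y)\mathcal{A}(y)\,dy.
\label{field}
\end{equation}
Each component of $F_j$ is a real function of $X$ plus an annihilation operator $a(h)$ with $|h| \leq C\omega^{1/2}|\widehat{f_{x_j}}|$. Thus $\|\omega^{-1/2}h\| \leq C\|f_{x_j}\|_2$ and $\|h\| \leq C\|f_{x_j}\|_{H^{1/2}}$. Let $Z_j \equiv (F_j + F_j^\dagger)/2$. By the commutation relations,
\begin{align}
\|Z_j\Psi\|^2 &\leq \tfrac12\|F_j\Psi\|^2 + \tfrac12\|F_j^\dagger\Psi\|^2 \leq \|F_j\Psi\|^2 + C\big\langle\|f_{x_j}\|_{H^{1/2}}^2\big\rangle\nonumber\\
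&\leq (1 + \eps)\|(\bM^*G)(x_j)\Psi\|^2 + \big\langle2\eps^{-1}|W(x_j)|^2 + C\|f_{x_j}\|_{H^{1/2}}^2\big\rangle.
\label{Z}
\end{align}

By \eqref{multipliers}, the maps $x \mapsto \bM\delta_x \in L^2$ and $x \mapsto f_x \in H^{1/2}$ are bounded and have bounded continuous derivatives. Also, $\beta$ enters \eqref{field} only through $\beta(x_i)$ with $i \neq j$, and it does so linearly. We may therefore integrate by parts in $x_j$ in the inequality $\|(\nabla_j - \frac12\beta(x_j) + Z_j)\Psi\|^2 \geq 0$, which gives
\[
\big\|\big(\nabla_j - \tfrac12\beta(x_j)\big)\Psi\big\|^2 \geq \re\big\langle\nabla_j\cdot F_j + \beta(x_j)\cdot F_j\big\rangle - \|Z_j\Psi\|^2.
\]
Because $G - G_{x_j}$ does not depend on $x_j$, we have $\nabla_j\cdot F_j + \beta(x_j)\cdot F_j = (\bM J_{x_j}, G - G_{x_j})$, where the pairing is in the variables $z, y$ only. Summing over $j$ and using \eqref{excess},
\begin{equation}
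\langle T\rangle - t \geq \re\big((\bM J)\Psi, G\Psi\big) - \int\rho(x)(\bM J_x, G_x)\,dx - \sum_j\|Z_j\Psi\|^2.
\label{summed}
\end{equation}
Finally, $\bM J = G + 2\bB\mathcal{E}$, and so
\begin{align}
\re\big((\bM J)\Psi, G\Psi\big) + \|\mathcal{E}\Psi\|^2 &= \|G\Psi\|^2 - \|\bB^*G\Psi\|^2 + \|\mathcal{E}\Psi + \bB^*G\Psi\|^2\nonumber\\
&\geq (1 + \eps)\sum_j\|(\bM^*G)(x_j)\Psi\|^2.
\label{square}
\end{align}
In the last step we applied \eqref{contraction}, for each $X$, to the $\mathbb{C}^3\otimes\mathcal{F}$-valued function $g = (G\Psi)(X)$. The lemma follows from \eqref{electric} and \eqref{Z}--\eqref{square}.
\end{proof}

\subsection{Computation of the Self-Energy}
Only one-particle quantities remain. We estimate them in two lemmas.

\begin{lemma}
\label{lemma.self}
\begin{align}
S(x) + 2\eps^{-1}|W(x)|^2 &\leq \int\theta_z(x)^2\Big[(1 + 3\eps)I_0\lambda_z^{1/4} + C\eps^{-2}s^3\lambda_z\log^3K\Big]\,dz\nonumber\\
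&\qquad + C\eps^{-1}\big(R^{-1} + R|\beta(x)|^2\big),\\
\|f_x\|_{H^{1/2}}^2 &\leq CR^{-1}\log K.
\end{align}
\end{lemma}
\begin{proof}
Since $0 \leq B_z \leq 1$, the quadratic form
\[
\mathcal{S}(u, w) \equiv \int\big[\|u_z\|^2 - 2(u_z, B_zw_z) + \|w_z\|^2\big]\,dz
\]
on pairs of real fields satisfies $0 \leq \mathcal{S}(u, w) \leq (\|u\| + \|w\|)^2$. We have $S(x) = \mathcal{S}(u, w)$ for $u_z = M_z(\theta_zJ_x)$ and $w_z = \theta_ze_x$. Write $u = u^0 + u^1$ and $w = w^0 + w^1$, where
\begin{align*}
u_z^0 &= \theta_z(x)M_z\nabla\delta_x, & u_z^1 &= -\big(\nabla\theta_z(x) + \beta(x)\theta_z(x)\big)M_z\delta_x,\\
w_z^0 &= \theta_z(x)e_x, & w_z^1 &= \big(\theta_z - \theta_z(x)\big)e_x.
\end{align*}
By \eqref{kernel}, $\|u^1\|^2 \leq CR(R^{-2} + |\beta(x)|^2)$. Next, $\int(\theta_z(y) - \theta_z(x))^2\,dz \leq C\min(1, |x - y|^2/R^2)$ and $|e_x(y)| \leq C|x - y|^{-2}$, so $\|w^1\|^2 \leq C/R$. The Cauchy--Schwarz inequality for $\mathcal{S}$ gives
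\begin{equation}
S(x) \leq (1 + \eps)\mathcal{S}(u^0, w^0) + C\eps^{-1}\big(R^{-1} + R|\beta(x)|^2\big).
\label{S}
\end{equation}
In $W(x) = \int\theta_z(x)[M_z(u_z - 2B_zw_z)](x)\,dz$ the terms $u^0, w^0$ contribute nothing, because they are odd under reflection through $x$ and the multipliers are radial. Hence
\begin{equation}
|W(x)|^2 \leq CR\big(\|u^1\| + 2\|w^1\|\big)^2 \leq C\big(R^{-1} + R|\beta(x)|^2\big).
\label{W}
\end{equation}

The main term is $\mathcal{S}(u^0, w^0) = \int\theta_z(x)^2\sigma_z\,dz$, where by Plancherel's theorem
\begin{align*}
\sigma_z &= \int\Big[k^2M_z^2 - 2\sqrt{2\pi}\,\chi_KM_zB_z + \frac{2\pi\chi_K^2}{k^2}\Big]\frac{dk}{(2\pi)^3}\\
&= \int\frac{k^2}{2L_z}\Big[1 - \cos2\varphi_z - \sqrt{\tau_z}\sin2\varphi_z + \frac{\tau_z}{2}\Big]\frac{dk}{(2\pi)^3} = \frac{1}{4\pi^2}\int\frac{\chi_K^2}{k^2}\,q(\tau_z)\,dk,
\end{align*}
with
\[
q(\tau) \equiv \frac{2}{\tau}\Big(1 + \frac{\tau}{2} - \sqrt{1 + \tau}\Big) = 1 - \frac{2}{1 + \sqrt{1 + \tau}}.
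\]
Now $q(2/r^4) = 1 + r^4 - r^2\sqrt{r^4 + 2}$. The substitution $|k| = (4\pi\lambda)^{1/4}r$ and \eqref{foldy} therefore show that
\[
\frac{1}{4\pi^2}\int\frac{q(8\pi\lambda|k|^{-4})}{k^2}\,dk = I_0\lambda^{1/4} \qquad (\lambda > 0).
\]
The function $q$ is increasing and concave with $0 \leq q(\tau) \leq \min(1, \tau)$, so $q(\tau + \tau') \leq q(\tau) + \min(1, \tau')$. Moreover,
\[
\tau_z \leq 8\pi(1 + \eps)^2\lambda_z|k|^{-4} + C\eps^{-2}s^3\lambda_z|k|^{-1}\log^2(2 + |k|).
\]
We bound the minimum by $1$ for $|k| \leq 1$ and by $\tau'$ for $|k| > 1$. As $s^3\lambda_z \geq 1$, the result is
\[
\sigma_z \leq (1 + \eps)^{1/2}I_0\lambda_z^{1/4} + C\eps^{-2}s^3\lambda_z\log^3K.
\]
Together with \eqref{S} and \eqref{W} this proves the first claim.

For the second, $f_x = \int\theta_z(x)\,\theta_zB_zM_z\delta_x\,dz$. Multiplication by $\theta_z$ on $H^{1/2}$ has norm at most $C\int(1 + |k|)^{1/2}|\widehat{\theta_z}|\,dk \leq CR^{-2}$, and $\int|\theta_z(x)|\,dz \leq CR^{3/2}$. The claim follows from \eqref{kernel}.
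\end{proof}

\begin{lemma}
\label{lemma.density}
Let $\rho_z \equiv \int\theta_z^2\rho$. Then
\begin{align}
\int\rho_z\lambda_z^{1/4}\,dz &\leq \int\rho^{5/4} + Nm^{1/4}s^{-3/4} + Cs^{-1/4}R^{3/4}(Nt)^{5/8},\label{density1}\\
s^3\int\rho_z\lambda_z\,dz &\leq CmN + Ct\min\big\{s^2N,\ s^3(Nt)^{1/2} + s^2R^2t\big\}.\label{density2}
\end{align}
\end{lemma}
\begin{proof}
Let $\phi = \sqrt{\rho}$, and let $O_z$ be the ball of radius $5R$ about $z$. It contains all the cubes in the definition of $\lambda_z$. Let $\phi_z$ be the mean of $\phi$ over $O_z$, and $t_z \equiv \int_{O_z}|\nabla\phi|^2$, so that $\int t_z\,dz = CR^3t$. Since $s^{-3}\eta_c$ is a probability density, the Sobolev--Poincar\'e inequality gives, for these cubes,
\[
\Big(s^{-3}\int\eta_c\phi^2\Big)^{1/2} \leq \phi_z + \Big(s^{-3}\int_{O_z}|\phi - \phi_z|^6\Big)^{1/6} \leq \phi_z + C(t_z/s)^{1/2}.
\]
Therefore
\begin{equation}
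\lambda_z^{1/2} \leq (ms^{-3})^{1/2} + \phi_z + C(t_z/s)^{1/2}.
\label{lambda}
\end{equation}
As functions of $z$, $\rho_z$ and $\phi_z$ are convolutions of $\rho$ and $\phi$ with probability densities, so their $L^p$ norms do not exceed those of $\rho$ and $\phi$. Also $\|\rho\|_3 \leq Ct$ by Sobolev's inequality. H\"older's inequality now gives
\[
\int\rho_z\phi_z^{1/2}\,dz \leq \|\rho\|_{5/4}\|\phi\|_{5/2}^{1/2} = \int\rho^{5/4}, \qquad \int\rho_zt_z^{1/4}\,dz \leq C\|\rho\|_{4/3}(R^3t)^{1/4},
\]
and $\|\rho\|_{4/3} \leq CN^{5/8}t^{3/8}$. Taking the square root of \eqref{lambda}, we obtain \eqref{density1}.

The first alternative in \eqref{density2} follows from $\int\eta_c\rho \leq Cs^2\|\rho\|_3$. For the second we square \eqref{lambda} and use $\int\rho_z\phi_z^2\,dz \leq \|\rho\|_2^2 \leq CN^{1/2}t^{3/2}$ and $\rho_z \leq \|\theta_z^2\|_{3/2}\|\rho\|_3 \leq Ct/R$.
\end{proof}

\subsection{The Lower Bound}
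Lemmas \ref{lemma.square}--\ref{lemma.density} show that, under \eqref{parameters}, every normalized $(s, m)$-rigid state in $\mathcal{D}$ satisfies
\begin{equation}
\langle\mathcal{H}\rangle \geq t - (1 + 3\eps)I_0\int\rho^{5/4} - C\mathcal{R},
\label{rigid.bound}
\end{equation}
where
\begin{align*}
\mathcal{R} \equiv {}& Nm^{1/4}s^{-3/4} + s^{-1/4}R^{3/4}(Nt)^{5/8} + \eps^{-1}\big(NR^{-1}\log K + Rt\big)\\
& + \eps^{-2}\log^3K\,\Big(mN + t\min\big\{s^2N,\ s^3(Nt)^{1/2} + s^2R^2t\big\}\Big).
\end{align*}
We use this on two scales. The first gives the sharp constant, and the second excludes states with large $t$.

\begin{proof}[Proof of Theorem \ref{theorem.smeared}]
Let
\[
R = N^{-0.37}, \qquad (s_1, m_1) = (N^{-0.43}, N^{0.27}), \qquad (s_2, m_2) = (N^{-0.51}, N^{0.32}).
\]
Both pairs satisfy \eqref{parameters}. Apply the IMS localization formula twice, with the partitions of Lemma \ref{lemma.rigid} for these two pairs. The error is at most $C(N^{1.32} + N^{1.38})$. It is thus enough to consider normalized states that are both $(s_1, m_1)$-rigid and $(s_2, m_2)$-rigid.

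Suppose first that $t \leq N^{3/2}$. With $(s_1, m_1)$ and $\eps = N^{-0.01}$,
\begin{align*}
\mathcal{R} &\leq N^{1.39} + N^{0.455}t^{5/8} + CN^{1.38}\log N + N^{-0.36}t + C\big(N^{1.29} + N^{-0.02}t\big)\log^3N\\
&\leq C\eps\big(N^{7/5} + t\big),
\end{align*}
where we used $N^{0.455}t^{5/8} = N^{-0.07}(N^{7/5})^{3/8}t^{5/8}$. By scaling in \eqref{dyson}, for any $a, b > 0$,
\[
at - bI_0\int\rho^{5/4} \geq -a^{-3/5}b^{8/5}AN^{7/5}.
\]
With $a = 1 - C\eps$ and $b = 1 + 3\eps$, \eqref{rigid.bound} becomes $\langle\mathcal{H}\rangle \geq -AN^{7/5} - C\eps N^{7/5}$, as claimed.

Suppose now that $t > N^{3/2}$. With $(s_2, m_2)$ and $\eps = 1$,
\[
\mathcal{R} \leq N^{1.4625} + N^{0.475}t^{5/8} + CN^{1.37}\log N + N^{-0.37}t + C\big(N^{1.32} + N^{-0.02}t\big)\log^3N,
\]
which is at most $CN^{-0.01}t$. Also $\int\rho^{5/4} \leq CN^{7/8}t^{3/8} \leq CN^{-1/16}t$. Hence $\langle\mathcal{H}\rangle \geq 0$ for large $N$.
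\end{proof}

We shall use the theorem in the following rescaled form. For $K = N^7$ and large $N$, uniformly for $\kappa$ and $U$ in compact subsets of $(0, \infty)$,
\begin{equation}
\kappa T + H_f + \sqrt{U}\sum_j\Phi\left(\frac{\omega^{1/2}\chi_K}{2\pi|k|}e^{-ikx_j}\right) + UV \geq -\frac{U^2}{\kappa}AN^{7/5} - CN^{7/5 - 1/100}.
\label{scaled}
\end{equation}
Indeed, if lengths are measured in units of $\kappa/U$, the left side becomes $U^2/\kappa$ times an operator $\mathcal{H}$ with cutoff $\kappa K/U$ and dispersion relation $\kappa U^{-2}\omega(Uk/\kappa)$.

\section{Proof of the Bounds for the Nelson Model}
\label{section.nelson}
We return to $\omega = |k|$ and $v = \sqrt{\alpha}\,|k|^{-1/2}$. Constants may now depend on $\alpha$.

\subsection{Removal of the Cutoff}
We use a Gross transformation, as Nelson did \cite{N}. Here, however, every particle gets its own lower cutoff $K_j$, and the dressing is built from functions of compact support in position space. Given $1 \leq K_1, \ldots, K_N \leq \Lambda$, put
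\[
\widehat{w}_j \equiv \frac{\chi_\Lambda - \chi_{K_j}}{k^2}, \qquad b_j \equiv 2v\widehat{w}_je^{-ikx_j}, \qquad b \equiv \sum_jb_j, \qquad \mathcal{U} \equiv e^{a(b) - a^\dagger(b)}.
\]
For finite $\Lambda$ the unitary $\mathcal{U}$ maps $\mathcal{D}$ onto itself, and it does not change supports in $X$. We compare $H_\Lambda + Q_\Lambda$ with
\[
H_{\mathbf{K}} \equiv \tfrac12T + H_f + \sum_j\Phi\big(v\chi_{K_j}e^{-ikx_j}\big) + UV.
\]

\begin{lemma}
\label{lemma.gross}
Let $0 < \delta \leq 1$, and let $\Psi \in \mathcal{D}$ be normalized. Assume that
\begin{equation}
\sum_{j : |x_j - y| \leq 1/K_j}K_j^{-1} \leq \delta^2 \qquad \text{for all } y \in \R^3 \text{ and } X \in \supp\Psi.
\label{overlap}
\end{equation}
Then, with constants depending only on $\alpha$,
\begin{equation}
\big\langle\mathcal{U}^\dagger(H_\Lambda + Q_\Lambda)\mathcal{U}\big\rangle \geq \big\langle H_{\mathbf{K}} - C_1\delta(T + H_f + V)\big\rangle - CN.
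\label{gross.lower}
\end{equation}
If $\Psi$ is the product of a function of $X$ and a coherent state of the field, then also
\begin{equation}
\big\langle\mathcal{U}^\dagger(H_\Lambda + Q_\Lambda)\mathcal{U}\big\rangle \leq \big\langle H_{\mathbf{K}} + C_1\delta(T + H_f + V)\big\rangle + C\sum_j\log(2K_j).
\label{gross.upper}
\end{equation}
\end{lemma}
\begin{proof}
Let $p_j = -i\nabla_j$ and $Y_j \equiv a(kb_j)$. We have $\mathcal{U}^\dagger a_k\mathcal{U} = a_k - b(k)$ and, because $(b, \nabla_jb)$ is real, $\mathcal{U}^\dagger p_j\mathcal{U} = p_j + \Phi(kb_j)$. Moreover $p_j\cdot Y_j - Y_j\cdot p_j = a(k^2b_j)$, and $\frac12k^2b_j = v(\chi_\Lambda - \chi_{K_j})e^{-ikx_j}$. It follows that $\mathcal{U}^\dagger(H_\Lambda + Q_\Lambda)\mathcal{U} = H_{\mathbf{K}} + \mathcal{R}_1 + \cdots + \mathcal{R}_5$, where
\begin{align*}
\mathcal{R}_1 &= \sum_j\big(p_j\cdot Y_j + Y_j^\dagger\cdot p_j\big), & \mathcal{R}_2 &= \frac12\sum_j\big(\Phi(kb_j)^2 - \|kb_j\|^2\big),\\
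\mathcal{R}_3 &= -\Phi(\omega b) + \|\omega^{1/2}b\|^2, & \mathcal{R}_4 &= -2\sum_{i \neq j}\big(v\chi_\Lambda e^{-ikx_i}, b_j\big),
\end{align*}
and
\begin{align*}
\mathcal{R}_5 &= Q_\Lambda + \sum_j\Big[\tfrac12\|kb_j\|^2 - 2\big(v\chi_\Lambda e^{-ikx_j}, b_j\big)\Big]\\
&= \sum_j\int v^2\left[\frac{\chi_\Lambda^2}{k^2/2 + |k|} - \frac{\chi_\Lambda^2 - \chi_{K_j}^2}{k^2/2}\right]dk.
\end{align*}

We estimate these terms for $X \in \supp\Psi$. Taking $y = x_j$ in \eqref{overlap} shows that $K_j^{-1} \leq \delta^2$. We have $|\widehat{w}_j| \leq \min(K_j^{-2}, |k|^{-2})$, so the inverse Fourier transform $w_j$ satisfies $\|w_j\|^2 \leq C/K_j$. By Newton's theorem, $w_j(y) = 0$ for $|y| > 1/K_j$. The Cauchy--Schwarz inequality at each $y$, together with \eqref{overlap}, then gives for arbitrary scalars or vectors $c_j$
\[
\Big\|\sum_jc_jw_j(\cdot - x_j)\Big\|^2 \leq \delta^2\sum_jK_j|c_j|^2\|w_j\|^2 \leq C\delta^2\sum_j|c_j|^2.
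\]
Now $\omega^{1/2}b_j = 2\sqrt{\alpha}\,\widehat{w}_je^{-ikx_j}$, and $\omega^{-1/2}kb_j$ is the same function multiplied by $k/|k|$. Thus the Gram matrix of the $3N$ functions $\omega^{-1/2}k_\nu b_j$ has norm at most $C\delta^2$, and we get
\begin{equation}
\sum_jY_j^\dagger\cdot Y_j \leq C\delta^2H_f, \qquad \|\omega^{1/2}b\|^2 \leq C\delta^2N.
\label{gram}
\end{equation}
Consequently $|\langle\mathcal{R}_1\rangle| \leq C\delta\langle T + H_f\rangle$ and $|\langle\mathcal{R}_3\rangle| \leq \delta\langle H_f\rangle + C\delta N$.

In $\mathcal{R}_4$ the angular integration produces a factor bounded by $(|k||x_i - x_j|)^{-1}$. Hence
\[
|\mathcal{R}_4| \leq C\sum_{i \neq j}\frac{1}{|x_i - x_j|}\int\frac{|\widehat{w}_j|}{k^2}\,dk \leq C\delta^2V.
\]
In each summand of $\mathcal{R}_5$ the region $|k| \leq 1$ gives a bounded contribution. For $|k| > 1$ the bracket is $2\chi_{K_j}^2/k^2 + O(|k|^{-3})$. Hence $-CN \leq \mathcal{R}_5 \leq C\sum_j\log(2K_j)$.

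To bound $\mathcal{R}_2$ from below we apply Lemma \ref{lemma.quadratic}, for fixed $X$, to the functions $k_\nu b_j$. The relevant matrix elements are
\[
\big(k_\nu b_i, \omega^{-1/2}k_{\nu'}b_j\big) = 4\alpha\int k_\nu k_{\nu'}|k|^{-3/2}\,\widehat{w}_i\widehat{w}_j\,e^{ik(x_i - x_j)}\,dk.
\]
For $i = j$ they are bounded by $CK_j^{-1/2} \leq C\delta$. For $i \neq j$ we use that the angular integral of $k_\nu k_{\nu'}|k|^{-2}e^{ikx}$ is bounded by $C\min(1, (|k||x|)^{-1}) \leq C(|k||x|)^{-1/2}$. This gives the bound $C|x_i - x_j|^{-1/2}\|w_i\|\|w_j\| \leq C\delta^2|x_i - x_j|^{-1/2}$. Lemma \ref{lemma.quadratic} therefore yields $\mathcal{R}_2 \geq -\delta H_f - C\delta(N + V)$, and \eqref{gross.lower} follows.

If the field is in a coherent state, then $\langle\mathcal{R}_2\rangle \leq 2\sum_j\langle Y_j^\dagger\cdot Y_j\rangle \leq C\delta^2\langle H_f\rangle$ by \eqref{gram}. This proves \eqref{gross.upper}.
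\end{proof}

\subsection{The Energy at the Threshold}
\begin{proof}[Proof of Theorem \ref{theorem.nelson}(a)]
We may assume that $N$ is large. Take $K_j = K = N^7$ for all $j$, and $\delta = N^{-3}$. Then \eqref{overlap} holds for every $X$.

For the lower bound put $\gamma = C_1\delta$ and $U' = U_c/(1 - \gamma)$. The hydrogen bound $|x|^{-1} \leq -\Delta + 1/4$ gives $V \leq NT + N^2$. So \eqref{gross.lower} implies, for $U = U_c$ and $\Lambda \geq K$,
\[
\mathcal{U}^\dagger(H_\Lambda + Q_\Lambda)\mathcal{U} \geq \big(\tfrac12 - CN^{-2}\big)T + (1 - \gamma)H_f + \sum_j\Phi\big(v\chi_Ke^{-ikx_j}\big) + U'V - CN.
\]
Since $v = \sqrt{U'}\,[(1 - \gamma)|k|]^{1/2}/(2\pi|k|)$, we can apply \eqref{scaled} with repulsion $U'$ and dispersion relation $(1 - \gamma)|k|$. The result is $-2AU_c^2N^{7/5} - CN^{7/5 - 1/100}$, uniformly in $\Lambda$, and \eqref{limit} gives the lower bound.

For the upper bound, choose a symmetric $\psi$ as in the second inequality of \eqref{bfl}, with $U = U_c$, and let $\rho = \rho_\psi$. In particular $\mathcal{P}_{U_c}(\psi) \leq 0$. Hardy's inequality gives $\int\rho(y)|x - y|^{-2}\,dy \leq 4\langle T\rangle$, and so $D(\rho) \leq N^{3/2}\langle T\rangle^{1/2}$. It follows that $\langle T\rangle$, $\langle V\rangle$, and $D(\rho)$ are all at most $CN^3$. By Newton's theorem and Hardy's inequality,
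\[
0 \leq D(\rho) - D(\rho*\mu_K) \leq \frac12\iint_{|x - y| \leq 2/K}\frac{\rho(x)\rho(y)}{|x - y|}\,dx\,dy \leq \frac{4N\langle T\rangle}{K} \leq C.
\]
Let $\Psi$ be the product of $\psi$ with the coherent state in which $a_k$ has the eigenvalue $-1_{\{|k| > r\}}|k|^{-1}v\chi_K\widehat{\rho}$. As $r \to 0$, $\langle H_f\rangle$ tends to $U_cD(\rho*\mu_K)$, and the expectation of the coupling term in $H_{\mathbf{K}}$ tends to $-2U_cD(\rho*\mu_K)$. By \eqref{gross.upper} and \eqref{limit},
\[
E_N(U_c) \leq \mathcal{P}_{U_c}(\psi) + CN\log N,
\]
which completes the proof.
\end{proof}

\subsection{Stability Above the Threshold}
\begin{proof}[Proof of Theorem \ref{theorem.nelson}(b)]
Fix $\delta \leq 1$ so small that $\gamma = C_1\delta \leq 1/2$ and
\[
U - \gamma - \frac{U_c}{1 - \gamma} \geq \frac{U - U_c}{2}.
\]
Let $0 < s \leq 1$ be chosen below. By the IMS formula with a product of one-particle partitions of unity, we may assume, at a cost of $CNs^{-2}$, that each particle $j$ is confined to one cube $\Gamma_{c_j}$. Let $\nu_c$ be the number of $j$ with $c_j = c$, and put
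\[
K_j \equiv s^{-1} + 125\,\delta^{-2}\nu_{c_j}.
\]
We take $\Lambda \geq s^{-1} + 125\,\delta^{-2}N$. If $|x_j - y| \leq 1/K_j$, then $|y - sc_j|_\infty \leq 2s$. For given $y$ this allows at most $125$ values of $c_j$, and each of them contributes at most $\delta^2/125$ to the sum in \eqref{overlap}. So Lemma \ref{lemma.gross} applies to $\mathcal{U}^\dagger$ times the localized state.

Completing the square in the field and using Newton's theorem,
\[
(1 - \gamma)H_f + \sum_j\Phi\big(v\chi_{K_j}e^{-ikx_j}\big) \geq -\frac{\alpha}{1 - \gamma}\int\Big|\sum_j\chi_{K_j}e^{-ikx_j}\Big|^2\frac{dk}{k^2} \geq -\frac{U_cV}{1 - \gamma} - C\sum_jK_j.
\]
The cubes have diameter less than $4s$, so $V \geq (8s)^{-1}\sum_c\nu_c(\nu_c - 1)$. Also
\[
\sum_jK_j = \big(s^{-1} + 125\,\delta^{-2}\big)N + 125\,\delta^{-2}\sum_c\nu_c(\nu_c - 1).
\]
By \eqref{gross.lower}, the expectation of $H_\Lambda + Q_\Lambda$ in the localized state is therefore at least
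\[
\left(\frac{U - U_c}{16s} - \frac{C}{\delta^2}\right)\sum_c\nu_c(\nu_c - 1) - C\big(s^{-1} + \delta^{-2}\big)N.
\]
We choose $s$, depending only on $\alpha$ and $U$, so that the first term is non-negative. With \eqref{limit} this proves the linear lower bound.

The existence of the limit now follows from subadditivity, $E_{N + N'}(U) \leq E_N(U) + E_{N'}(U)$, which is proved as for the polaron \cite{GM}. By \eqref{limit} it suffices to check it for finite $\Lambda$. There, finite sums of vectors $\psi\otimes a^\dagger(f_1)\cdots a^\dagger(f_n)\Omega$, with $\Omega$ the vacuum and $\psi, f_i \in C_0^\infty$, are a form core. Take such a state for each of the two clusters and translate the second, together with its bosons, by $y$. Combine the two by multiplying the wave functions and the polynomials in $a^\dagger$. As $|y| \to \infty$, every Wick contraction between the clusters tends to zero by the Riemann--Lebesgue lemma, and so does their Coulomb interaction. The energy thus tends to the sum of the two energies.
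\end{proof}

\section{Proof of the Bounds for the Polaron Model}
\label{section.polaron}
For the polaron the cutoff is easier to remove. We now have $\omega = 1$, $U_c = \sqrt{2}\alpha$, and $v = \sqrt{U_c}/(2\pi|k|)$. The Hamiltonian
\[
H^{\rm F} \equiv \tfrac12T + H_f + \sum_j\Phi\big(ve^{-ikx_j}\big) + U_cV
\]
is defined as a quadratic form on $\mathcal{D}$.

\begin{proof}[Proof of Theorem \ref{theorem.polaron}]
Minimizing over the field in a product state gives the Pekar--Tomasevich functional, so $\inf\operatorname{spec}H^{\rm F} \leq E_N^{\rm PT}(U_c)$; see \cite[Section 1.1]{FLST}. In view of the upper bound in \eqref{bfl}, both statements will follow from a lower bound on $H^{\rm F}$.

Let $K = N^7$ and $Y_j \equiv a\big(k|k|^{-2}v(1 - \chi_K)e^{-ikx_j}\big)$. Following Lieb and Yamazaki \cite{LY}, we write
\[
\Phi\big(v(1 - \chi_K)e^{-ikx_j}\big) = p_j\cdot(Y_j - Y_j^\dagger) - (Y_j - Y_j^\dagger)\cdot p_j.
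\]
Since $\int|k|^{-2}v^2(1 - \chi_K)^2\,dk \leq C/K$, the expectation of this operator is at most $CK^{-1/2}\|p_j\Psi\|\langle H_f + 1\rangle^{1/2}$ in absolute value. Summing over $j$, we find with $\gamma = C(N/K)^{1/2} = CN^{-3}$ that
\[
H^{\rm F} \geq \big(\tfrac12 - \gamma\big)T + (1 - \gamma)H_f + \sum_j\Phi\big(v\chi_Ke^{-ikx_j}\big) + U_cV - \gamma.
\]
As for the Nelson model, the bound $V \leq NT + N^2$ lets us replace the repulsion $U_c$ by $U' = U_c/(1 - \gamma)$, at the cost of $CN^{-2}T + C$. Then \eqref{scaled}, with the constant dispersion relation $1 - \gamma$, gives
\[
H^{\rm F} \geq -2AU_c^2N^{7/5} - CN^{7/5 - 1/100}
\]
for large $N$. The remaining values of $N$ are covered by increasing $C$.
\end{proof}

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{theorem}{0}
\section*{Appendix A: A Sampling Inequality}
The following estimate, used in \eqref{sampling}, is of Plancherel--P\'olya type. What matters for us is that the leading constant is $1$.

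\begin{lemma}
\label{lemma.sampling}
There is a constant $C_0$ such that, for $s > 0$, $0 < \eps \leq 1$, and every continuous square-integrable $F$ on $\R^3$ with values in a Hilbert space,
\begin{equation}
s^3\sum_c\sup_{\Gamma_c}|F|^2 \leq \Big(F, \big[1 + \eps + C_0\eps^{-2}|sk|^3\log^2(2 + |sk|)\big]F\Big).
\end{equation}
\end{lemma}
\begin{proof}
By scaling we may take $s = 1$. The square root of the left side is a norm, which we call $\|F\|_*$. Suppose first that $\widehat{F}$ is supported in $|k| \leq 2^n$, with $n \geq 0$. Let $g$ be a Schwartz function with $\widehat{g} = 1$ on the unit ball, and let $g_n(x) = 8^ng(2^nx)$. Then $F = g_n*F$, so $|F|^2 \leq \|g\|_1\,|g_n|*|F|^2$. Since $\sum_c\sup_{x \in \Gamma_c}|g_n(x - y)| \leq C8^n$ for all $y$, we get
\begin{equation}
\|F\|_*^2 \leq C8^n\|F\|^2.
\label{bandlimited}
\end{equation}

In general write $F = \sum_{n \geq 0}F_n$, where $F_0$ contains the frequencies $|k| \leq 1$ and $F_n$ those with $2^{n - 1} < |k| \leq 2^n$. We have
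\[
\sup_{\Gamma_c}|F_0| \leq \|F_0\|_{L^2(c + [0, 1]^3)} + C\sup_{\Gamma_c}|\nabla F_0|.
\]
Applying \eqref{bandlimited} to $\nabla F_0$ and to each $F_n$ with $n \geq 1$, we obtain $\|F\|_* \leq \|F\| + C\|\nabla F_0\| + C\sum_{n \geq 1}8^{n/2}\|F_n\|$. Hence
\[
\|F\|_*^2 \leq (1 + \eps/2)\|F\|^2 + C\eps^{-1}\Big(\|\nabla F_0\|^2 + \sum_{n \geq 1}n^28^n\|F_n\|^2\Big).
\]
The lemma follows, because $C\eps^{-1}k^2 \leq \eps/2 + C'\eps^{-2}|k|^3$.
\end{proof}

\setcounter{section}{2}
\setcounter{equation}{0}
\setcounter{theorem}{0}
\section*{Appendix B: A Gaussian Estimate for Squares of Field Operators}
Here we prove the bound on $\mathcal{R}_2$ used in Lemma \ref{lemma.gross}. It rests on the fact that, for a sum of Wick squares, second-order perturbation theory gives a lower bound.

\begin{lemma}
\label{lemma.quadratic}
Let $\omega = |k|$, and let $h_1, \ldots, h_r \in L^2(\R^3)$ satisfy $\omega^{-1/2}h_i \in L^2$ and $\overline{h_i(-k)} = -h_i(k)$. Then for every $\delta > 0$,
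\begin{equation}
\delta H_f + \frac12\sum_i\big(\Phi(h_i)^2 - \|h_i\|^2\big) \geq -\frac{1}{4\delta}\sum_{i, j}\big|(h_i, \omega^{-1/2}h_j)\big|^2.
\end{equation}
\end{lemma}
\begin{proof}
Call the left side $H$. The functions with $\overline{h(-k)} = -h(k)$ form a real Hilbert space that is invariant under $e^{-u\omega}$. We use the Gaussian representation of $\mathcal{F}$ over this space \cite{Si}. In it the $\Phi(h_i)$ are multiplication operators, $\Omega = 1$, and $e^{-\tau H}$ preserves positivity. Thus $(\psi, e^{-\tau H}\psi) \leq \|\psi\|_\infty^2(\Omega, e^{-\tau H}\Omega)$. Since bounded functions are dense,
\[
\inf\operatorname{spec}H = -\lim_{\tau \to \infty}\tau^{-1}\log(\Omega, e^{-\tau H}\Omega).
\]

Let $\phi_i(u)$ be the centered Gaussian process with covariance $(h_i, e^{-\delta|u - u'|\omega}h_j)$. Let $\mathcal{C}$ be its covariance operator on $L^2([0, \tau]; \R^r)$, which is non-negative and trace class, with eigenvalues $c_n$. The Feynman--Kac--Nelson formula \cite{Si} and the inequality $c - \log(1 + c) \leq c^2/2$ give
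\begin{align*}
(\Omega, e^{-\tau H}\Omega) &= \mathbb{E}\exp\Big(-\frac12\sum_i\int_0^\tau\big(\phi_i(u)^2 - \|h_i\|^2\big)\,du\Big)\\
&= \prod_n\frac{e^{c_n/2}}{\sqrt{1 + c_n}} \leq \exp\big(\tfrac14\tr\mathcal{C}^2\big).
\end{align*}
With $P(k, k') \equiv \sum_ih_i(k)\overline{h_i(k')}$ and $|k| + |k'| \geq 2\sqrt{|k||k'|}$, we have
\begin{align*}
\tr\mathcal{C}^2 &\leq 2\tau\int_0^\infty\sum_{i, j}\big|(h_i, e^{-\delta u\omega}h_j)\big|^2\,du = \frac{2\tau}{\delta}\iint\frac{|P(k, k')|^2}{|k| + |k'|}\,dk\,dk'\\
&\leq \frac{\tau}{\delta}\sum_{i, j}\big|(h_i, \omega^{-1/2}h_j)\big|^2,
\end{align*}
which proves the lemma.
\end{proof}

\end{document}
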